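# The continuum limits of Bakry–Émery graphs are the RCD spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weighted graphs satisfying the Bakry–Émery condition CD(K,n), with mesh tending to zero, subconverge to RCD(K,n) spaces. No bound on degrees, edge weights or the measure is assumed. Conversely, every compact RCD(K,N) space is a limit of finite graphs satisfying CD(K−o(1), N+11). We also prove that CD(K,∞) implies stochastic completeness whenever the Laplacian is essentially self-adjoint. Thus either one of the two hypotheses in the theorem of Hua and Lin suffices, and a question of Keller and Münch is answered. Applications include a Bishop–Gromov inequality that does not depend on the degree, and the classification up to quasi-isometry of transitive graphs with CD(0,∞).

## 1. Introduction

### Setting

A *graph* $G=(V,q,m)$ consists of a countable set $V$, a measure $m>0$, and rates $q(x,y)\ge0$ with $m(x)q(x,y)=m(y)q(y,x)$. All graphs are connected and locally finite. A graph is *simple* if $m\equiv1$ and $q\in\{0,1\}$. With $\nabla_{xy}f=f(y)-f(x)$, put

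$$\Delta f(x)=\sum_yq(x,y)\nabla_{xy}f,\qquad \Gamma(f,g)(x)=\tfrac12\sum_yq(x,y)\nabla_{xy}f\,\nabla_{xy}g,$$

and $\Gamma f=\Gamma(f,f)$, $\Gamma_2f=\frac12\Delta\Gamma f-\Gamma(f,\Delta f)$. The minimal heat semigroup is $P_t$.

For $\tau\ge0$, the condition $\mathrm{CD}_\tau(K,n)$ means
$$\Gamma_2f\ge K\,\Gamma f+\tfrac1n(\Delta f-\tau\Delta^2f)^2\quad\text{for all }f.$$
The case $\tau=0$ is the usual condition $\mathrm{CD}(K,n)$. We allow $\tau>0$ because a simple graph with degrees at most $D$ and $\mathrm{CD}(0,\infty)$ satisfies $\mathrm{CD}_{1/2}(0,D(D+3))$, by Guo, Huang and Huang [GHH, §3.1].

We call $G$ *essentially self-adjoint* if $\Delta$ on the finitely supported functions $C_c$ is essentially self-adjoint in $\ell^2(m)$. Equivalently, $\Delta h=h$ has no nonzero solution in $\ell^2$. Each of the following is sufficient.

- $\Delta$ is bounded.
- $\inf m>0$, by the maximum principle. This covers all simple graphs.
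- $G$ is *complete* in the sense of [HL]: there are $\eta_k\in C_c$ with $\eta_k\uparrow1$ and $\|\Gamma\eta_k\|_\infty\to0$. Indeed, summation by parts gives $\|\eta_kh\|_2^2\le\sum h^2\,\Gamma(\eta_k)\,m$.

We use the canonical metric [Da]
$$d(x,y)=\sup\{f(x)-f(y):\Gamma f\le1\}$$
and its open balls $B(x,r)$. We say that $G$ has *mesh at most $s$* if
$$\sum_{y:\,d(x,y)>s}q(x,y)\,d(x,y)^3\le s\qquad\text{for all }x.$$
This holds if all edges have length at most $s$, and it also permits rare long jumps.

Every simple graph has mesh at most $\sqrt2$ and satisfies $d\le\sqrt2\,d_{\rm graph}$. If its degrees are at most $D$, then also $d\ge\sqrt{2/D}\,d_{\rm graph}$. The rescaled graph $G/r=(V,r^2q,m)$ has metric $d/r$, and its parameters $(s,K,n,\tau)$ become $(s/r,r^2K,n,\tau/r^2)$.

### Previous results

Hua and Lin [HL] proved the gradient estimate and stochastic completeness under $\mathrm{CD}(K,\infty)$ for graphs that are complete *and* have $\inf m>0$. They noted that the possible volume growth was unclear. Keller and Münch [KM] proved the gradient estimate under an ellipticity condition. They showed that a stochastically complete simple graph with $\mathrm{CD}(K,\infty)$, $K>0$, is finite, and left open whether stochastic completeness must be assumed.

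Volume doubling under $\mathrm{CD}(0,n)$ is due to Münch [Mü] and to Pajot and Russ [PR]. Under $\mathrm{CD}(0,\infty)$, doubling was proved for edge-regular graphs in [BPS], and doubling and the Poincaré inequality for all bounded-degree simple graphs in [GHH]. Ding, Liu and Zhou [DLZ] treated uniformly elliptic weights. They obtained log-Harnack and Li–Yau inequalities and the sharp growth exponent $\lfloor D/2\rfloor$.

All these volume estimates depend on degree or ellipticity bounds, and none identifies the large-scale geometry. In the continuum, the Bakry–Émery condition characterizes RCD spaces [AGS, EKS]. That theory requires a strongly local Dirichlet form and does not apply to graphs.

### New results

**Theorem A.** *Let $G$ be essentially self-adjoint and satisfy $\mathrm{CD}(K,\infty)$. Then $P_t1=1$, and $\Gamma P_tf\le e^{-2Kt}P_t\Gamma f$ whenever $f$ and $\Gamma f$ are bounded. If $K>0$, then $m(V)<\infty$.*

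*In particular, every simple graph with $\mathrm{CD}(K,\infty)$ is stochastically complete, and it is finite if $K>0$.*

The main results are the next two theorems.

**Theorem B.** *Let $1<n<\infty$. Let $(G_k,o_k)$ be pointed essentially self-adjoint graphs satisfying $\mathrm{CD}_{\tau_k}(K_k,n)$, with mesh at most $s_k$. Suppose $K_k\to K$ and $s_k,\tau_k\to0$. Then a subsequence of*
$$\big(V_k,\ d_k,\ m_k/m_k(B(o_k,1)),\ o_k\big)$$
*converges in the pointed measured Gromov–Hausdorff sense to an $\mathrm{RCD}(K,n)$ space, possibly a point. Along this subsequence, $P^k_t(x_k,\cdot)$ converges weakly to the heat kernel measure at $x$ whenever $x_k\to x$ and $t>0$.*

**Theorem C.** *Let $1<N<\infty$. Every compact $\mathrm{RCD}(K,N)$ space is a measured Gromov–Hausdorff limit of finite graphs satisfying $\mathrm{CD}(K_k,N+11)$, with $K_k\to K$ and mesh tending to zero.*

Together they give a discrete characterization of synthetic Ricci bounds.

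> A compact metric measure space with full support is $\mathrm{RCD}(K,N)$ for some finite $N$ if and only if, for some finite $n$, it is a limit of finite $\mathrm{CD}(K-o(1),n)$ graphs with vanishing mesh.

**Corollary D.** *For $n,\lambda>1$ and $\varepsilon>0$ there is $r_0=r_0(n,\lambda,\varepsilon)$ with the following property. Every essentially self-adjoint $\mathrm{CD}(0,n)$ graph with mesh at most $s$ satisfies*
$$m(B(x,\lambda r))\le(\lambda^n+\varepsilon)\,m(B(x,r))<\infty\qquad(x\in V,\ r\ge r_0s).$$

This applies to all simple $\mathrm{CD}(0,n)$ graphs, including those of unbounded degree. Some restriction on $r$ is necessary, since all finite cliques satisfy $\mathrm{CD}(0,4)$.

**Corollary E.** *Let $G_k$ be simple $\mathrm{CD}(0,\infty)$ graphs with degrees at most $D$, and let $r_k\to\infty$. For any base points, the normalized spaces $G_k/r_k$ subconverge to an $\mathrm{RCD}(0,D(D+3))$ space.*

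*Every vertex-transitive simple $\mathrm{CD}(0,\infty)$ graph is quasi-isometric to $\mathbb Z^j$ for some $j\ge0$. A finitely generated group with a $\mathrm{CD}(0,\infty)$ Cayley graph is virtually abelian.*

For Ollivier curvature, the analogue of the last two statements is due to Brena and Bruè [BB], together with [BHM]. We do not claim that the dimensions $N+11$ and $D(D+3)$ are optimal.

**Notation.** We write
$$I_K(t)=\int_0^te^{2K\sigma}d\sigma,\qquad \operatorname{Var}_tf=P_t(f^2)-(P_tf)^2,\qquad \Lambda(f)=\|\Gamma f\|_\infty^{1/2},$$
and use $\operatorname{Var}_t$ for other semigroups as well. Every $f$ is $\Lambda(f)$-Lipschitz for $d$. Let $\mathcal A$ be the space of bounded $f$ with $\Lambda(f)<\infty$.

## 2. Proof of Theorem A

Let $Q(f)=\|\Gamma f\|_1$. Let $\mathcal F$ be the form domain and $\mathcal D$ the operator domain, with its graph norm. Put $U_\lambda=\int_0^\infty e^{-\lambda t}P_t\,dt$ and $U=U_1$. We use the minimality of the resolvent [KL]: if $v,\mu\ge0$ and $(\lambda-\Delta)v\ge\mu$, then $v\ge U_\lambda\mu$ and $(\lambda-\Delta)U_\lambda\mu=\mu$.

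Let $\mathcal T=\{P_t\psi:\psi\in C_c,\ t\ge0\}$. This class is preserved by $\Delta$ and is contained in $\mathcal D\cap\ell^1\cap\ell^\infty$. For $f\in\mathcal T$ we have $f^2\in\mathcal F$ and $\Delta f^2=2f\Delta f+2\Gamma f\in\ell^1$. Approximating $\varphi$ in $\mathcal F$ by uniformly bounded functions in $C_c$ gives
$$\langle\varphi,\Delta f^2\rangle=-Q(\varphi,f^2)=\langle\Delta\varphi,f^2\rangle\qquad(\varphi\in\mathcal D\cap\ell^\infty).\tag{2.1}$$
The first three steps prove the corresponding identity for $\Gamma f$.

**Step 1: $\Delta\Gamma f\in\ell^1$ for $f\in\mathcal T$.** The bilinear form $\mathcal B=\Gamma_2-K\Gamma$ is pointwise positive semidefinite. For $g\in C_c$ we have $\|\mathcal Bg\|_1=\|\Delta g\|_2^2-KQ(g)$. Since $C_c$ is a core, Fatou's lemma gives
$$\|\mathcal Bg\|_1\le C\|g\|_{\mathcal D}^2\qquad(g\in\mathcal D).\tag{2.2}$$
Hence $\Delta\Gamma f=2\mathcal Bf+2K\Gamma f+2\Gamma(f,\Delta f)\in\ell^1$.

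**Step 2: $\Gamma f\in\ell^2$ for $f\in\mathcal T$.** Taking $\varphi=U1_x$ in (2.1) gives $f^2=U(f^2-2f\Delta f-2\Gamma f)$. Therefore $U\Gamma f\le C\,U1$.

By Step 1, the function $h=\Gamma f+U|(1-\Delta)\Gamma f|$ lies in $\ell^1$. It satisfies $h\ge\Gamma f$ and $(1-\Delta)h\ge0$. Fix a vertex $o$ and let $h_j=\min(h,jU1_o)$. Then $h_j\uparrow h$ and $\mu_j:=(1-\Delta)h_j\ge0$.

The function $z=h_j-U\mu_j$ satisfies $0\le z\le jU1_o$ and $(1-\Delta)z=0$. Minimality, applied to $jU1_o-z$, forces $z=0$. Thus
$$\langle h_j,\Gamma f\rangle=\langle\mu_j,U\Gamma f\rangle\le C\langle\mu_j,U1\rangle=C\|h_j\|_1\le C\|h\|_1.$$
Letting $j\to\infty$ gives $\|\Gamma f\|_2^2\le\langle h,\Gamma f\rangle<\infty$.

**Step 3: $\langle\Delta\varphi,\Gamma f\rangle=\langle\varphi,\Delta\Gamma f\rangle$ for $\varphi,f\in\mathcal T$.** For $w\in C_c$, summation by parts gives
$$\langle\varphi,\Gamma(w,f)\rangle=-\langle w,\ \varphi\Delta f+\Gamma(\varphi,f)\rangle.$$
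By Step 2, $\Gamma(\varphi,f)\in\ell^2$. By density, $|\langle\varphi,\Gamma(w,f)\rangle|\le C\|w\|_2$ for all $w\in\mathcal F$.

Choose $g_j\in C_c$ with $g_j\to f$ in $\mathcal D$. Since $\Gamma(g_j,f)\in C_c$,
$$\langle\Delta\varphi,\Gamma(g_j,f)\rangle=\big\langle\varphi,\ 2\mathcal B(g_j,f)+2K\Gamma(g_j,f)+\Gamma(g_j,\Delta f)+\Gamma(\Delta g_j,f)\big\rangle.$$
The term with $\mathcal B$ converges by (2.2) and Cauchy–Schwarz. The last term converges by the bound just proved. The other terms converge because $g_j\to f$ in $\mathcal F$. This proves the identity.

**Step 4: the reverse Poincaré inequality.** Let $\psi\in C_c$. The curve $\sigma\mapsto P_\sigma1_x$ is $C^1$ in $\ell^\infty$, and $\sigma\mapsto P_{t-\sigma}\psi$ is $C^1$ in $\mathcal F$. So (2.1) and Step 3 justify the usual identities
$$\partial_\sigma P_\sigma\big((P_{t-\sigma}\psi)^2\big)=2P_\sigma\Gamma(P_{t-\sigma}\psi),\qquad \partial_\sigma P_\sigma\Gamma(P_{t-\sigma}\psi)=2P_\sigma\Gamma_2(P_{t-\sigma}\psi).$$
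The second gives $P_\sigma\Gamma(P_{t-\sigma}\psi)\ge e^{2K\sigma}\Gamma P_t\psi$. Integrating the first, we get
$$2I_K(t)\,\Gamma P_t\psi\le\operatorname{Var}_t\psi.\tag{2.3}$$
By dominated convergence and local finiteness, (2.3) holds for all bounded $\psi$.

**Step 5: stochastic completeness.** Fix $\lambda>2|K|$ and put $v=\lambda U_\lambda1$. Then $\Delta v=\lambda(v-1)$, so
$$\Delta\Gamma v=2\Gamma_2v+2\lambda\Gamma v\ge\lambda\Gamma v.$$
By (2.3) and Minkowski's inequality, for $0<\delta<1$,
$$\sqrt{\Gamma v}\le\int_0^\infty\lambda e^{-\lambda t}\Big(\frac{P_t1}{2I_K(t)}\Big)^{1/2}dt\le C\sqrt\delta+\Big(\frac{v}{2I_K(\delta)}\Big)^{1/2}.$$
So for every $\varepsilon>0$ there is $C_\varepsilon$ such that $z=C_\varepsilon v+\varepsilon-\Gamma v\ge0$. Also $(\lambda-\Delta)z\ge C_\varepsilon\lambda$. Minimality gives $z\ge C_\varepsilon v$, that is, $\Gamma v\le\varepsilon$. Hence $v$ is constant. Its equation gives $v=1$, so $P_t1=1$.

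**Step 6: the gradient estimate on $\mathcal A$.** The random walk does not explode. Dynkin's formula, stopped on leaving larger and larger finite sets, therefore gives two facts.

- **(E)** If $w,g$ are bounded, $\alpha>0$ and $(\alpha-\Delta)w\le g$, then $w\le U_\alpha g$.
- **(P)** If $w$ is bounded on $[0,t]\times V$, is $C^1$ in time, and $H=(\Delta-\partial_t)w\ge0$, then $w_t+\int_0^tP_{t-\sigma}H_\sigma\,d\sigma=P_tw_0$.

Let $f\in\mathcal A$ and $u=\lambda U_\lambda f$. By (2.3), $\Gamma u$ is bounded. From $\Delta u=\lambda(u-f)$ and $2\Gamma(u,f)\le\Gamma u+\Gamma f$ we get $(\lambda+2K-\Delta)\Gamma u\le\lambda\Gamma f$. By (E), $\Lambda(u)^2\le(1+2K/\lambda)^{-1}\Lambda(f)^2$.

With $\lambda=j/t$, the iterates $(\lambda U_\lambda)^jf$ converge pointwise to $P_tf$. Thus $\Lambda(P_tf)\le e^{-Kt}\Lambda(f)$. We may now apply (P) to $e^{2Kt}\Gamma P_tf$:
$$e^{2Kt}\Gamma P_tf+2\int_0^te^{2K\sigma}P_{t-\sigma}\mathcal B(P_\sigma f)\,d\sigma=P_t\Gamma f.\tag{2.4}$$
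This proves the gradient estimate. Applying (P) to $(P_tf)^2$ then gives
$$\operatorname{Var}_tf\le2I_{-K}(t)\,P_t\Gamma f\qquad(f\in\mathcal A).\tag{2.5}$$

**Step 7: $K>0$.** By (2.3), $|\partial_tP_tf(x)|\le C_x\|f\|_\infty I_K(t)^{-1/2}$, which is integrable at infinity. So $P_t(x,\cdot)$ converges in total variation to a probability measure. For some $y$, the $\ell^2$-limit of $P_t1_y$ is therefore nonzero. This limit has zero energy, so it is constant. Hence $m(V)<\infty$. ∎

**Lemma 2.1.** *Suppose in addition that $\mathrm{CD}_\tau(K,n)$ holds. Then, for $f\in\mathcal A$,*
$$e^{2Kt}\Gamma P_tf+\tfrac2nI_K(t)\big((1-\tau\Delta)\Delta P_tf\big)^2\le P_t\Gamma f,\tag{2.6}$$
$$\|P_tf-f\|_\infty\le\omega(t)\Lambda(f),\qquad\omega(t):=C(\sqrt t+t).\tag{2.7}$$
*For bounded $f$ and $t\ge t_0>0$,*
$$\|\Delta P_tf\|_\infty+\|\Delta^2P_tf\|_\infty\le C_{t_0}\|f\|_\infty.\tag{2.8}$$
*Apart from $t_0$, the constants depend only on $n$ and a bound for $|K|$.*

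*Proof.* Jensen's inequality in (2.4) gives (2.6), provided that $\Delta^iP_\sigma f$ is bounded and $P_{t-\sigma}\Delta^iP_\sigma f=\Delta^iP_tf$ for $i=1,2$ and $0<\sigma\le t$. In that case (E) also gives
$$\|\Delta P_tf\|_\infty\le\|(1-\tau\Delta)\Delta P_tf\|_\infty\le\Big(\frac n{2I_K(t)}\Big)^{1/2}\Lambda(f).\tag{2.9}$$
The proviso holds for $f\in\mathcal T$. Combining (2.9) with (2.3), we obtain $\|\Delta P_{2t}\psi\|_\infty\le\sqrt n\,\|\psi\|_\infty/(2I_K(t))$ for $\psi\in C_c$.

By dominated convergence, this bound and the identity $P_t\Delta P_\sigma\psi=\Delta P_{t+\sigma}\psi$, for $\sigma>0$, extend to all bounded $\psi$. In particular $\Delta^2P_{2\sigma}=(\Delta P_\sigma)^2$ on $\ell^\infty$. This proves (2.8), and it proves the proviso for all $f\in\mathcal A$. Integrating (2.9) gives (2.7) for $t\le1$, and iteration gives it for all $t$. ∎

## 3. Geometry above the mesh scale

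In this section $G$ is essentially self-adjoint, satisfies $\mathrm{CD}_\tau(K,n)$, and has mesh at most $s$. "For small $s$" means below a threshold depending only on $n$, a bound for $|K|$, and the numerical parameters in the statement.

The main difficulty is that $\Gamma(d(x,\cdot))$ has no a priori bound. We therefore cannot use distance functions as cutoffs. We first bound packing numbers without cutoffs, and then use that bound to construct them.

The mesh condition gives
$$\sum_yq(x,y)|\nabla_{xy}f|^3\le3s\Lambda(f)^3,\qquad\sum_{y:\,d(x,y)\ge r}q(x,y)\le\frac s{r^3}\quad(r>s).\tag{3.1}$$
Let $\Phi$ be smooth and $\mathbf f=(f_1,\dots,f_j)$, with $\|f_i\|_\infty,\Lambda(f_i)\le L$. The first-order Taylor remainder of $\nabla_{xy}\Phi(\mathbf f)$ is $O(\sum_i|\nabla_{xy}f_i|^2)$. By (3.1), its square has $q(x,\cdot)$-sum $O(s)$. Hence
$$\sqrt{\Gamma\Phi(\mathbf f)}\le\sum_i|\partial_i\Phi(\mathbf f)|\sqrt{\Gamma f_i}+C\sqrt s,\tag{3.2}$$
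where $C$ depends only on $j$, $L$ and the second derivatives of $\Phi$ on $[-L,L]^j$.

**Lemma 3.1.** *Fix $j,R,\varepsilon$. Let $\Psi:\mathbb R^j\to\mathbb R$ be 1-Lipschitz for the maximum norm, with $\Psi(0)=0$. Let $\|f_i\|_\infty\le R$ and $\Lambda(f_i)\le1$. For small $s$ there is $u$ with $\Lambda(u)\le1$ and $\|u-\Psi(\mathbf f)\|_\infty\le\varepsilon$.*

*Proof.* Mollify $\Psi$ to obtain $\Phi$ with $|\Phi-\Psi|\le\varepsilon/2$, $\sum_i|\partial_i\Phi|\le1$, and second derivatives bounded in terms of $j,\varepsilon$. By (3.2), $u=\Phi(\mathbf f)/(1+C\sqrt s)$ works. ∎

The next proof starts from the interpolation behind Wang's log-Harnack inequality [Wa], used on graphs in [DLZ]. We replace integration along paths by an average in time, which removes the need for ellipticity.

**Lemma 3.2.** *For $0<t\le1$ there is $C_t$ such that the following holds for each $R\ge1$ and small $s$. If $0\le f\le1$, $d(x,y)\le R$ and $P_{2t}f(y)\ge\frac12$, then $P_{2t}f(x)\ge e^{-C_tR^2}$.*

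*Proof.* For $a\ge4$, to be chosen in terms of $R$, $t$ and $|K|$, put
$$v_\sigma=1+(e^a-1)P_{t+\sigma}f,\qquad\psi_\sigma=P_\sigma\log v_{t-\sigma}\in[0,a]\qquad(0\le\sigma\le t).$$
By (2.3), $\Lambda(\log v_\sigma)\le L:=e^a(2I_K(t))^{-1/2}$. The function
$$H=\frac{\Delta v}v-\Delta\log v=\sum_yq(\cdot,y)\big(e^{\nabla\log v}-1-\nabla\log v\big)$$
is nonnegative. Since $e^b\ge1+b+b^2/2+b^3/6$, (3.1) gives $H\ge\Gamma(\log v)-sL^3/2$.

By (P) applied to $-\log v$,
$$\psi_{\sigma_1}-\psi_{\sigma_2}=\int_{\sigma_1}^{\sigma_2}P_\sigma H_{t-\sigma}\,d\sigma.$$
So $\psi_\sigma$ is nonincreasing in $\sigma$. The gradient estimate gives $\int_0^te^{2K\sigma}\Gamma\psi_\sigma\,d\sigma\le2a$ for small $s$. The average $\bar\psi=t^{-1}\int_0^t\psi_\sigma\,d\sigma$ therefore has $\Lambda(\bar\psi)\le C\sqrt{a/t}$, and $\psi_t\le\bar\psi\le\psi_0$.

Concavity gives $\log v_0\ge aP_tf$. Hence
$$\frac a2\le\psi_t(y)\le\psi_0(x)+CR\sqrt{a/t}\le e^aP_{2t}f(x)+CR\sqrt{a/t}.$$
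With $a=\max(4,16C^2R^2/t)$ we get $P_{2t}f(x)\ge e^{-a}$. ∎

By pointwise compactness, the supremum defining $d$ is attained. After scaling and truncation we obtain the following: whenever $|\alpha-\beta|\le d(x,y)$, there is $f$ with $\Lambda(f)\le1$, $f(x)=\alpha$, $f(y)=\beta$, and all values between $\alpha$ and $\beta$.

**Lemma 3.3.** *For $r>0$ and $R\ge1$ there is $M$ such that, for small $s$, every $r$-separated subset of a ball of radius $R$ has fewer than $M$ points.*

*Proof.* Choose $t\le1$ with $\omega(2t)\le r/8$, and an integer $M>e^{C_tR^2}$. Suppose $x_1,\dots,x_M\in B(x,R)$ are $r$-separated. For $i\ne j$ choose $f_{ij}=-f_{ji}$ with $\Lambda(f_{ij})\le1$, $|f_{ij}|\le r/2$ and $f_{ij}(x_i)=r/2$.

Put $\varphi_i=(\min_{j\ne i}f_{ij})_+$. The sets $A_i=\{\varphi_i>0\}$ are disjoint. Lemma 3.1 with $\varepsilon=r/16$, together with (2.7), gives $P_{2t}\varphi_i(x_i)\ge r/4$. So $P_{2t}1_{A_i}(x_i)\ge1/2$. Lemma 3.2 now gives
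$$1\ge\sum_iP_{2t}1_{A_i}(x)\ge Me^{-C_tR^2}>1,$$
a contradiction. ∎

**Lemma 3.4.** *Fix $R,\varepsilon$. Let $F$ be 1-Lipschitz for $d$, supported in a ball $B(o,R)$, with $|F|\le R$. For small $s$ there is $u$ with $\Lambda(u)\le1$, $\|u-F\|_\infty\le\varepsilon$, and $u=0$ wherever $F=0$.*

*Proof.* Let $\delta=\varepsilon/12$. By Lemma 3.3, $B(o,R+1)$ has a $\delta$-net $Y$ of bounded size. For $a,b\in Y$ choose $f_{ab}$ agreeing with $F$ at $a$ and $b$, with $\Lambda(f_{ab})\le1$ and $|f_{ab}|\le R$. Then $\max_a\min_bf_{ab}=F$ on $Y$.

Lemma 3.1 gives $u_0$ with $\Lambda(u_0)\le1$ and $|u_0-F|\le\delta$ on $Y$. Hence $|u_0-F|\le3\delta$ on $B(o,R+1)$. Put
$$u_1=\operatorname{sign}(u_0)\,(|u_0|-3\delta)_+\,1_{B(o,R+1)}.$$
Then $|u_1|\le|F|$ and $|u_1-F|\le6\delta$. We have $|\nabla u_1|\le|\nabla u_0|$ except on edges joining $B(o,R)$ to the complement of $B(o,R+1)$. By (3.1), $\Gamma u_1\le1+R^2s$. Take $u=u_1/\sqrt{1+R^2s}$. ∎

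Apply Lemma 3.4 and (2.7) to $F=(r-d(x,\cdot))_+$. For fixed $r$ this gives
$$P_t\big(x,V\setminus B(x,r)\big)\le\omega(t)/r+o(1)\quad\text{as }s\to0,\tag{3.3}$$
uniformly in $x$, $t$ and $G$.

Choose $t\le1$ with $\omega(2t)\le r/4$. Then Lemma 3.2 gives $P_{2t}1_{B(x,r)}\ge e^{-C_tR^2}$ on $B(x,R)$. Summing against $m$, we find for $R\ge1$ and small $s$ that
$$m(B(x,R))\le e^{C(r)R^2}\,m(B(x,r)).\tag{3.4}$$
The same argument, with $B(x,r)$ replaced by a finite set $A$ satisfying $P_{2t}(x,A)\ge1/2$, shows that $m(B(x,R))<\infty$.

## 4. Proof of Theorem B

### The characterization of RCD spaces

Let $(X,d)$ be a proper metric space with a Radon measure $m$ of full support. Write $\operatorname{lip}f(x)=\lim_{r\to0}\operatorname{Lip}(f|_{B(x,r)})$, which is upper semicontinuous in $x$. The Cheeger energy $\operatorname{Ch}(f)=\int|\nabla f|^2dm$ is the $L^2$-lower semicontinuous relaxation of $\int(\operatorname{lip}f)^2dm$ from the compactly supported Lipschitz functions $\operatorname{Lip}_c(X)$. Its domain is $W^{1,2}$.

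Every $f\in W^{1,2}$ has approximants $f_j\in\operatorname{Lip}_c$ with $f_j\to f$ and $\operatorname{lip}f_j\to|\nabla f|$ in $L^2$ [AGS′]. For Lipschitz functions, $|\nabla f|\le\operatorname{lip}f$.

We use [EKS, Theorem 7], together with the equality of $\mathrm{RCD}^*$ and $\mathrm{RCD}$ [CM, Li]. Suppose $X$ is a length space and $m(B(o,R))\le Ce^{CR^2}$. Then $X$ is $\mathrm{RCD}(K,N)$ if and only if the following three conditions hold.

1. $\operatorname{Ch}$ is a quadratic form. We denote its generator by $\Delta_X$ and its semigroup by $H_t$.
2. Every $f\in W^{1,2}$ with $|\nabla f|\le1$ has a 1-Lipschitz representative.
3. For $f\in W^{1,2}$ and $t>0$, almost everywhere,
$$e^{2Kt}|\nabla H_tf|^2+\frac{2t^2}{N\,I_{-K}(t)}(\Delta_XH_tf)^2\le H_t|\nabla f|^2.\tag{BL}$$

### The limit space and its semigroup

Normalize $m_k(B(o_k,1))=1$. By Lemma 3.3, (3.4) and Gromov's diagonal argument, a subsequence converges to a proper pointed metric measure space $(X,d,m,o)$. By (3.4), $m$ has full support and $m(B(o,R))\le e^{CR^2}$ for $R\ge1$.

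Realize the convergence by isometric embeddings in a separable metric space $Z$. Every bounded sequence $x_k\in V_k$ then subconverges to a point of $X$.

For functions $u_k$ on $V_k$, write $u_k\to f$ if they are uniformly bounded and $u_k(x_k)\to f(x)$ whenever $x_k\to x$. Such a limit is continuous. Call the sequence *tame* if also $\sup_k\Lambda(u_k)<\infty$.

By (3.3), the measures $P^k_t(x_k,\cdot)$ lose no mass at infinity when $x_k$ stays bounded. By (2.3) and (2.8), they are equicontinuous in total variation as functions of $(t,x_k)$, for $t$ bounded away from zero. After a further diagonal extraction, there are Markov kernels $T_t$ on $X$ with
$$P^k_t(x_k,\cdot)\rightharpoonup T_t(x,\cdot)\qquad(x_k\to x,\ t>0).$$

Skorokhod's representation and Fatou's lemma give the following fact. Suppose $w_k$ is uniformly bounded, $h\in C_b(X)$, and $\limsup w_k(x_k)\le h(x)$ whenever $x_k\to x$. Then $\limsup P^k_tw_k(x_k)\le T_th(x)$ whenever $x_k\to x$. In particular, $u_k\to f$ implies $P^k_tu_k\to T_tf$.

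The semigroup law and reversibility therefore pass to the limit. So $T_t$ is an $m$-symmetric Markov semigroup, and it preserves $m$. By (2.3),
$$\operatorname{Lip}(T_tf)\le(2I_K(t))^{-1/2}\|f\|_\infty\qquad(f\in C_b(X)).\tag{4.1}$$

### Discrete gradients and metric slopes

**Lemma 4.1.**

*(a) Let $f\in\operatorname{Lip}_c(X)$ and $L>\operatorname{Lip}f$. There are $u_k\to f$ with $\Lambda(u_k)\le L$, supported in an $o(1)$-neighbourhood of $\operatorname{supp}f$. Moreover, $\Gamma u_k(x_k)\to0$ if $x_k\to x\notin\operatorname{supp}f$.*

*(b) Let $u_k\to f$ be tame and let $h$ be continuous. If $\limsup\Gamma u_k(x_k)\le h(x)$ whenever $x_k\to x$, then $(\operatorname{lip}f)^2\le h$.*

*(c) Let $f\in\operatorname{Lip}_c(X)$ and $h\in C_b(X)$ with $h>\operatorname{lip}f$. There is a tame sequence $u_k\to f$ with $\limsup\Gamma u_k(x_k)\le h(x)^2$ whenever $x_k\to x$.*

*Proof.* (a) Extend $f$ to an $L$-Lipschitz function $F$ on $Z$ with support in a ball $B(o,R)$. Choose $\delta_k\to0$ so that $V_k\cap B(o,R)$ lies within $\delta_k$ of $X$. On $V_k$, the function $F_k=\operatorname{sign}(F)(|F|-L\delta_k)_+$ is supported within $\delta_k$ of $\operatorname{supp}f$. Apply Lemma 3.4 to $F_k/L$, with errors tending to zero sufficiently slowly. The last assertion follows from (3.1).

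(b) Fix $x$ and $L>\sqrt{h(x)}$. By compactness there is $r>0$ with $\Gamma u_k\le L^2$ on $V_k\cap B(x,4r)$ for large $k$. Let $L'>L$. By (a), choose $w_k\to L(2r-d(x,\cdot))_+$ with $\Lambda(w_k)\le L'$. Put
$$a_k=\max\big(u_k-f(x)+Lr,\ Lr/4\big).$$
Let $\Phi$ be a mollified minimum, with $|\partial_1\Phi|+|\partial_2\Phi|\le1$ and $\Phi(a,b)=\min(a,b)$ when $|a-b|\ge Lr/8$.

Outside $B(x,4r)$ we have $w_k=0$, so $\partial_1\Phi(a_k,w_k)=0$ there. Thus (3.2) gives $\Lambda(\Phi(a_k,w_k))\le L'+o(1)$. The limit of these functions is $L'$-Lipschitz and equals $f-f(x)+Lr$ near $x$. Hence $\operatorname{lip}f(x)\le L'$.

(c) Cover $\operatorname{supp}f$ by finitely many balls $B_i$ with $\operatorname{Lip}(f|_{B_i})<L_i\le\inf_{B_i}h$. Choose $f_i\in\operatorname{Lip}_c(X)$ equal to $f$ on $B_i$, with $\operatorname{Lip}f_i<L_i$. Choose nonnegative $\chi_i\in\operatorname{Lip}_c(X)$ supported in $B_i$, with $\sum\chi_i\le1$ and equality on $\operatorname{supp}f$.

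By (a), take $u^0_k\to f$, $u^i_k\to f_i$ and $\chi^i_k\to\chi_i$, with $\Lambda(u^i_k)\le L_i$. Put
$$u_k=u^0_k+\sum_i\chi^i_k(u^i_k-u^0_k).$$
Then $u_k\to f$, and (3.2) gives
$$\sqrt{\Gamma u_k}\le\Big|1-\sum_i\chi^i_k\Big|\sqrt{\Gamma u^0_k}+\sum_i|u^i_k-u^0_k|\sqrt{\Gamma\chi^i_k}+\sum_i|\chi^i_k|L_i+o(1).$$
Evaluate at $x_k\to x$. In the first term, and in each summand of the second, one factor tends to zero and the other is bounded. The third term tends to $\sum\chi_i(x)L_i\le h(x)$. ∎

Let $f\in\operatorname{Lip}_c(X)$ and take $u_k$ as in (c). By (2.8), the second time derivatives of $P^k_tu_k$ are uniformly bounded for $t$ away from zero. Hence $\Delta P^k_tu_k\to\partial_tT_tf$ and $\tau_k\Delta^2P^k_tu_k\to0$.

Pass to the limit in (2.3), (2.5) and (2.6), applying (b) to $P^k_tu_k$. Then let $h$ decrease to $\operatorname{lip}f$. We obtain
$$2I_K(t)(\operatorname{lip}T_tf)^2\le\operatorname{Var}_tf\le2I_{-K}(t)\,T_t\big((\operatorname{lip}f)^2\big),\tag{4.2}$$
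$$e^{2Kt}(\operatorname{lip}T_tf)^2+\tfrac2nI_K(t)(\partial_tT_tf)^2\le T_t\big((\operatorname{lip}f)^2\big).\tag{4.3}$$

### Verification of the RCD conditions

**Condition 1.** By (2.7) and (a), $T_tf\to f$ uniformly as $t\to0$ for $f\in\operatorname{Lip}_c$. So $T_t$ is strongly continuous on $L^2(m)$. Its closed quadratic form is
$$\mathcal E(f)=\lim_{t\to0}\frac{\|f\|_2^2-\|T_tf\|_2^2}{2t}=\lim_{t\to0}\frac1{2t}\int\operatorname{Var}_tf\,dm.$$
The upper bound in (4.2) gives $\mathcal E(f)\le\int(\operatorname{lip}f)^2dm$ on $\operatorname{Lip}_c$. By relaxation, $\mathcal E\le\operatorname{Ch}$.

The lower bound gives $2I_K(t)\operatorname{Ch}(T_tf)\le\|f\|_2^2-\|T_tf\|_2^2$. By lower semicontinuity this holds for all $f\in L^2$, and letting $t\to0$ gives $\operatorname{Ch}\le\mathcal E$. So $\operatorname{Ch}=\mathcal E$ is quadratic, and $T_t=H_t$.

**Condition 3.** Apply (4.3) to approximants $f_j$ of $f\in W^{1,2}$ with $\operatorname{lip}f_j\to|\nabla f|$ in $L^2$. The right side and the term $(\Delta_XH_tf_j)^2$ converge in $L^1$. Gradient bounds are stable under $L^2$-limits. Since $I_K(t)I_{-K}(t)\ge t^2$, we obtain (BL) with $N=n$. In the same way, $\operatorname{Var}_tf\le2I_{-K}(t)H_t|\nabla f|^2$ almost everywhere.

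**Condition 2.** First let $f\in\operatorname{Lip}_c$ with $|\nabla f|\le L$. Then $\operatorname{Var}_tf\le2I_{-K}(t)L^2$ everywhere, by continuity. Take $u_k$ as in (a). Their supports are uniformly bounded, so (3.3) gives $\operatorname{Var}_tu_k(x_k)\to0$ if $d(o_k,x_k)\to\infty$. Together with convergence along bounded sequences, this yields
$$\limsup_k\|\operatorname{Var}_tu_k\|_\infty\le2I_{-K}(t)L^2.$$
By (2.3), $\limsup_k\Lambda(P^k_tu_k)\le e^{-Kt}L$. So $H_tf$ is $e^{-Kt}L$-Lipschitz. Letting $t\to0$ shows that $f$ is $L$-Lipschitz.

Now let $f\in W^{1,2}$ with $|\nabla f|\le1$. By truncation we may assume that $f$ is bounded. By (4.1) and approximation, $g=H_\delta f$ has a bounded Lipschitz representative. By (BL), $|\nabla g|\le e^{-K\delta}$. Apply the first case to $g\cdot\min(1,(2-d(o,\cdot)/R)_+)$ and let $R\to\infty$. This shows that $g$ is $e^{-K\delta}$-Lipschitz. Now let $\delta\to0$.

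**The length property.** Let $r>d(x,y)/2$, and suppose that $B(x,r)$ and $B(y,r)$ are at positive distance. Then $f=(r-d(x,\cdot))_+-(r-d(y,\cdot))_+$ has $\operatorname{lip}f\le1$, while $f(x)-f(y)=2r>d(x,y)$. This contradicts Condition 2. So approximate midpoints exist, and the complete space $X$ is a length space.

Thus $X$ is $\mathrm{RCD}(K,n)$. ∎

## 5. Proof of Theorem C

Let $(X,d,m)$ be a compact $\mathrm{RCD}(K,N)$ space. We may assume that $m(X)=1$ and that $X$ is not a point. We use the following standard facts [AGS, EKS, JLZ, St].

- The measure $m$ has no atoms.
- The heat kernel is symmetric, positive and jointly continuous, and it is bounded for $t\ge t_0>0$. Its Gaussian upper bound gives $\int d(x,y)^4H_t(x,dy)\le Ct^2$.
- The analogues of (2.3) and (2.5) hold.
- By (BL), $\operatorname{Lip}H_tf\le e^{-Kt}\operatorname{Lip}f$, and $\|\Delta_XH_tf\|_\infty\le Ct^{-1/2}\operatorname{Lip}f$ for $t\le1$.

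Fix a small $\varepsilon>0$, and put $\kappa=K/(1+2K\varepsilon)$ and $n=N+11$. For a Markov kernel $M$, let $L_M=(M-I)/\varepsilon$, with associated forms $\Gamma^M$ and $\Gamma_2^M$. Expanding the definitions gives
$$4\varepsilon^2\Big(\Gamma^M_2f-\kappa\Gamma^Mf-\tfrac1n(L_Mf)^2\Big)(x)=\mathcal Q_M\big(f-f(x)\big)(x),\tag{5.1}$$
where
$$\mathcal Q_M(f)=M^2(f^2)-4M(fMf)+(2-2\varepsilon\kappa)M(f^2)+\big(2-\tfrac4n\big)(Mf)^2.$$

We show that the resolvent kernel satisfies $\mathrm{CD}(\kappa,n)$. We then smooth it and discretize it.

**Step 1: the resolvent.** Let $S=(1-\varepsilon\Delta_X)^{-1}=\mathbb EH_T$, where $T$ is exponential with mean $\varepsilon$. Write $L=L_S$. The operator $S$ maps bounded functions to Lipschitz functions.

For bounded Borel $f$, put $g=Sf$ and $h=Lf=\Delta_Xg$. Since $f=g-\varepsilon h$, we have $(1-\varepsilon\Delta_X)g^2=f^2-\varepsilon^2h^2-2\varepsilon|\nabla g|^2$. Therefore
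$$S(f^2)-g^2=2\varepsilon S|\nabla g|^2+\varepsilon^2S(h^2),\tag{5.2}$$
$$\Gamma^Sf=S|\nabla g|^2+\tfrac\varepsilon2(S+I)(h^2).\tag{5.3}$$
As $L$ commutes with $S$, polarizing (5.3) gives $\Gamma^S_2f=SA+E$, where
$$A=\tfrac12L|\nabla g|^2-\langle\nabla g,\nabla Lg\rangle,\qquad E=\tfrac\varepsilon2(S+I)\Gamma^Sh.$$

By (BL) and the inequality $e^{2KT}|a|^2-2\langle a,b\rangle\ge-e^{-2KT}|b|^2$,
$$\begin{aligned}2\varepsilon A&=\mathbb E\big[H_T|\nabla g|^2+|\nabla g|^2-2\langle\nabla g,\nabla H_Tg\rangle\big]\\&\ge\mathbb E\big[1-e^{-2KT}\big]\,|\nabla g|^2+\frac2N\,\mathbb E\,\frac{(TH_Th)^2}{I_{-K}(T)}.\end{aligned}$$
We have $\mathbb E[1-e^{-2KT}]=2\varepsilon\kappa$, $\mathbb EI_{-K}(T)=\varepsilon/(1+2K\varepsilon)$ and $\mathbb E[TH_T]=\varepsilon S^2$. Cauchy–Schwarz and Jensen's inequality give
$$SA\ge\kappa S|\nabla g|^2+\frac{1+2K\varepsilon}N(S^3h)^2.$$

By (5.3), $\Gamma^Sh\ge\frac1{2\varepsilon}(S+I)[(Sh-h)^2]$. Hence
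$$E\ge\tfrac14\big[(S^3h-S^2h)^2+2(S^2h-Sh)^2+(Sh-h)^2\big]\ge\tfrac1{10}(S^3h-h)^2.$$
Finally, $S(h^2)\le2h^2+4\varepsilon\Gamma^Sh$. So the last term of (5.3) is at most $\frac32\varepsilon h^2+4\varepsilon E$. For small $\varepsilon$, these estimates give, almost everywhere,
$$\begin{aligned}\Gamma_2^Sf-\kappa\Gamma^Sf&\ge(1-O(\varepsilon))\Big[\frac{(S^3h)^2}N+\frac{(h-S^3h)^2}{10}\Big]-O(\varepsilon)h^2\\&\ge\Big(\frac1{N+10}-O(\varepsilon)\Big)h^2\ \ge\ \frac{h^2}n.\end{aligned}$$

If $f$ vanishes on a ball, (5.1) gives $\mathcal Q_S(f)\ge0$ almost everywhere on that ball. By continuity this holds everywhere on it. Apply this to $f1_{X\setminus B(x,r)}$ and let $r\to0$. Since $m$ has no atoms,
$$\mathcal Q_S(f)\ge0\quad\text{on }X,\text{ for every bounded Borel }f.\tag{5.4}$$

**Step 2: smoothing.** Let $M=H_\eta S$ with $0<\eta\le\varepsilon^2$. Its density $p(x,y)$ is continuous and symmetric. It is bounded below by a constant $c_\varepsilon>0$ independent of $\eta$, so $\|f\|_2^2\le C_\varepsilon M(f^2)$. We claim that, for fixed $\varepsilon$,
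$$|\mathcal Q_M(f)-H_\eta\mathcal Q_S(f)|\le o(1)\,M(f^2)\quad\text{as }\eta\to0,\tag{5.5}$$
uniformly in $f$ and in the point of $X$.

Conditioning on whether $T\le\zeta$ gives
$$S=(1-a_\zeta)H_\zeta S+a_\zeta W_\zeta,\qquad a_\zeta=1-e^{-\zeta/\varepsilon},$$
where $W_\zeta$ is an average of the $H_t$ with $t\le\zeta$. In particular, $H_\zeta S\le e^{\zeta/\varepsilon}S$ as kernels. Splitting $S^2=\int t\varepsilon^{-2}e^{-t/\varepsilon}H_t\,dt$ at $t=1$ shows that $S^2\le C_\varepsilon S$. Therefore $MW_\eta+M^2\le C_\varepsilon M$.

Since $S-M=a_\eta(W_\eta-M)$, Jensen's inequality gives
$$|M(S-M)(f^2)|+|M(f\,(S-M)f)|\le C_\varepsilon a_\eta M(f^2).$$
The only other term in (5.5) is a multiple of $H_\eta((Sf)^2)-(Mf)^2=\operatorname{Var}_\eta(Sf)$. For any $\zeta>0$ we have $\operatorname{Lip}(H_\zeta Sf)\le C_\zeta\|f\|_2$ and $a_\zeta W_\zeta\le S$. Hence
$$\operatorname{Var}_\eta(Sf)\le2\operatorname{Var}_\eta(H_\zeta Sf)+2a_\zeta^2H_\eta W_\zeta(f^2)\le(C_{\varepsilon,\zeta}\,\eta+2a_\zeta)M(f^2).$$
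Letting $\eta\to0$ and then $\zeta\to0$ proves (5.5). By (5.4), we can fix $\eta$ so that $\mathcal Q_M(f)\ge-\varepsilon^2M(f^2)$.

**Step 3: the finite graph.** Let $0<\delta\le\varepsilon$. Partition $X$ into finitely many Borel cells $C_i$ of positive measure and diameter at most $\varepsilon$, and pick $x_i\in C_i$. Let $\bar p_{ij}$ be the average of $p$ over $C_i\times C_j$. Take the cells so small that $|p/\bar p_{ij}-1|\le\delta$ on each $C_i\times C_j$. Define $G_\varepsilon$ by
$$V=\{x_i\},\qquad m_\varepsilon(x_i)=m(C_i),\qquad q(x_i,x_j)=\bar p_{ij}\,m(C_j)/\varepsilon\quad(i\neq j).$$

Identify functions on $V$ with functions that are constant on cells. The graph Laplacian is then $L_{\bar M}$, where $\bar M$ is the Markov kernel with density $\bar p$. Since $p$ is bounded above and below,
$$|\mathcal Q_{\bar M}(f)-\mathcal Q_M(f)|\le C_{\varepsilon,\eta}\,\delta\,\bar M(f^2).$$
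For small $\delta$ we obtain $\mathcal Q_{\bar M}(f)\ge-2\varepsilon^2\bar M(f^2)$. By (5.1), $G_\varepsilon$ satisfies $\mathrm{CD}(\kappa-\varepsilon,N+11)$.

**Step 4: convergence.** Now let $\varepsilon\to0$. Let $d_\varepsilon$ be the canonical metric of $G_\varepsilon$. We show that $d_\varepsilon-d\to0$ uniformly on $V\times V$.

Suppose $\Gamma f\le1$ on $G_\varepsilon$. Then
$$M(f^2)-(Mf)^2+(Mf-f)^2\le2\varepsilon(1+\delta)\quad\text{on }X.$$
Put $g=Mf$, so that $|g-f|\le2\sqrt\varepsilon$. Apply (5.2) to $H_\eta f$ and use $S((H_\eta f)^2)\le M(f^2)$. This gives
$$2\varepsilon S|\nabla g|^2+(Sg-g)^2\le2\varepsilon(1+\delta).$$
Consequently $|Sg-f|\le4\sqrt\varepsilon$, and
$$|\nabla Sg|\le\mathbb E\big[e^{-KT}(H_T|\nabla g|^2)^{1/2}\big]\le\Big(\frac{1+\delta}{1+2K\varepsilon}\Big)^{1/2}.$$
So $f$ is uniformly close to a $(1+o(1))$-Lipschitz function on $X$. This proves $d_\varepsilon\le d+o(1)$.

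Conversely, let $F$ be 1-Lipschitz on $X$ and put $f=H_{\sqrt\varepsilon}F$. Then $\|f-F\|_\infty=o(1)$, $\operatorname{Lip}f\le1+o(1)$ and $\|\Delta_Xf\|_\infty\le C\varepsilon^{-1/4}$. Hence
$$M\big((f-f(x))^2\big)(x)=\mathbb E\big[\operatorname{Var}_{T+\eta}f+(H_{T+\eta}f-f)^2\big](x)\le2\varepsilon(1+o(1)).$$
Replacing $f$ by $f(x_i)$ on each cell changes its values by $O(\varepsilon)$. Thus $\Lambda(f|_V)\le1+o(1)$, uniformly in $F$. Taking $F=d(x_i,\cdot)$ gives $d_\varepsilon\ge d-o(1)$.

The set $V$ is $\varepsilon$-dense and $m_\varepsilon\rightharpoonup m$. So $G_\varepsilon\to X$ in the measured Gromov–Hausdorff sense. Finally, for fixed $s>0$ and small $\varepsilon$, the fourth moment bound gives
$$\sum_{j:\,d_\varepsilon(x_i,x_j)>s}q(x_i,x_j)\,d_\varepsilon(x_i,x_j)^3\le\frac C\varepsilon M\big(x_i,X\setminus B(x_i,s/2)\big)\le\frac{C\varepsilon}{s^4}.$$
So the mesh tends to zero. ∎

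## 6. Proofs of the corollaries

**Corollary D.** Finiteness follows by rescaling from the remark after (3.4). Suppose the inequality fails for graphs $G_k$, points $x_k$ and radii $r_k$ with $s_k/r_k\to0$. By Theorem B, the normalized spaces $(G_k/r_k,x_k)$ subconverge to an $\mathrm{RCD}(0,n)$ space $(X,d,m,x)$. Weak convergence gives $m(B(x,1))\le1$ and $m(\bar B(x,\lambda))\ge\lambda^n+\varepsilon$. This contradicts the Bishop–Gromov inequality $m(\bar B(x,\lambda))\le\lambda^nm(B(x,1))$ of [St]. ∎

**Corollary E.** By [GHH, §3.1], $G_k/r_k$ satisfies $\mathrm{CD}_{\tau_k}(0,D(D+3))$ with $\tau_k=1/(2r_k^2)$. Its mesh is at most $\sqrt2/r_k$. Theorem B gives the first assertion.

Let $G$ be infinite, vertex-transitive and $\mathrm{CD}(0,\infty)$. It has polynomial growth [GHH]. By the theorems of Gromov and Trofimov [Gr, Tr], it is quasi-isometric to a finitely generated torsion-free nilpotent group $\mathsf N$. For a Cayley graph, $\mathsf N$ can be taken to be a subgroup of finite index.

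Let $\rho_i$ be the rank of the $i$-th quotient of the lower central series of $\mathsf N$. By Pansu [Pa], the asymptotic cone of $\mathsf N$ is a Carnot group $\mathsf N_\infty$. It has topological dimension $\sum\rho_i$ and Hausdorff dimension $\sum i\rho_i$.

The metrics $d$ and $d_{\rm graph}$ are comparable, so the first assertion shows that $\mathsf N_\infty$ is bi-Lipschitz to a finite-dimensional RCD space. Such a space has a Euclidean tangent cone at almost every point [MN]. Blow up the bi-Lipschitz map at one of these points. Since $\mathsf N_\infty$ is homogeneous and has dilations, it is bi-Lipschitz to a Euclidean space.

Its two dimensions therefore agree, so $\rho_i=0$ for $i\ge2$. The commutator subgroup of $\mathsf N$ is then finite, hence trivial, and $\mathsf N\cong\mathbb Z^j$. ∎
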